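\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GC}{\mathsf{GC}_2}
\newcommand{\B}{\mathcal B}
\newcommand{\h}{\mathfrak h}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title[Canonical forms and commuting classes]{Canonical Forms on Trivalent Graphs\\ and Commuting Classes in Graph Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomology of the even commutative graph complex is a graded Lie algebra whose degree zero part is free. Brown conjectured that canonical differential forms generate a much larger free Lie algebra inside it, and Willwacher found a relation at thirteen loops which contradicts this. We prove that this Lie algebra has an infinite-dimensional abelian retract, spanned by the tetrahedron and one explicit trivalent class in every loop order $4m+2\geq 14$. It therefore has infinite cohomological dimension, needs infinitely many relations, and has no free subalgebra of finite codimension. The commuting classes all come from canonical forms. We show that canonical integrals over trivalent graphs satisfy one quadratic relation for every canonical form, and we evaluate the resulting classes for all products of two primitive forms.
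\end{abstract}

\maketitle

\section{Cohomology of the commutative graph complex}

We work with the cochain complex dual to the graph complex of \cite{Brown}. We first fix conventions and recall what is known about its Lie algebra structure.

\subsection{Definitions}
Let $G$ be a graph with $e_G$ edges and $h_G$ loops. An \emph{orientation} of $G$ is an ordering of its edges modulo even permutations. We write orientations as exterior products, so that $e\wedge G$ means that the edge $e$ precedes the edges of $G$.

Let $\GC$ be the $\Q$-vector space spanned by isomorphism classes of connected oriented graphs without tadpoles, all of whose vertices have degree $\geq3$. Reversing the orientation changes the sign, so a graph with a double edge is zero. The \emph{degree} of $G$ is $e_G-2h_G$, and its \emph{defect} is
\[
\sum_v(\deg v-3)=3h_G-3-e_G\geq 0 .
\]
We identify a function $a$ on oriented graphs with $\sum_G a(G)\,G/|\Aut G|$, and extend it by zero to graphs which are not allowed in $\GC$. Set
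\[
(d^*a)(G)=\sum_e a(G/e),\qquad (\delta^*a)(G)=\sum_e a(G\backslash e),\qquad
(a*b)(G)=\sum_{\gamma}a(\gamma)\,b(G/\gamma),
\]
where $\gamma$ runs over connected subgraphs. The orientations are fixed by $G=e\wedge G/e$, $G=e\wedge G\backslash e$ and $G=\gamma\wedge G/\gamma$ respectively.

On linear combinations of graphs, $d^*$ splits a vertex into two vertices of degree $\geq 3$, and $\delta^*$ joins two distinct vertices by an edge. In both cases the new edge comes first. The product $a*b$ inserts $a$ into a vertex of $b$ and reattaches the half-edges at that vertex in all possible ways. The differential $d^*$ and the bracket
\[
[a,b]=a*b-(-1)^{\deg a\deg b}\,b*a
\]
make $\GC$ a differential graded Lie algebra. The operator $d^*$ lowers the defect by $1$, the operator $\delta^*$ raises it by $2$, and the bracket of elements of defects $s$ and $s'$ has defect $s+s'+3$.

\begin{defn}
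Let $\h=H(\GC,d^*)$ be the graded Lie algebra of graph cohomology, and let $\h_{\rm top}\subset\h$ be its part of defect zero. Thus $\h_{\rm top}$ is the space of trivalent graphs modulo the image of $d^*$.
\end{defn}

\subsection{Examples}\label{sect:ym}
The tetrahedron defines a non-zero class $\sigma_3\in\h_{\rm top}$.

Let $1\leq k<l$ with $k+l=3m$. Take two disjoint cycles of lengths $2k+1$ and $2l+1$, and join a vertex of one to a vertex of the other by an edge. Attach a loose edge to each of the remaining $6m$ vertices, and fix an ordering of all the edges. Given a partition of the loose edges into triples, let each triple end at a new vertex. The sum of the resulting trivalent graphs, over all partitions, will be denoted by $Y_{k,l}$. Define
\[
y_m=[Y_{m,2m}]\in\h_{\rm top}\qquad (m\geq1).
\]
This class has $4m+2$ loops and odd degree $4m-1$.

\subsection{Known results}
\begin{enumerate}
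\item The Lie algebra $\h$ vanishes in negative degrees, and in degree zero it is the Grothendieck--Teichm\"uller Lie algebra \cite{WGRT}. The latter contains a free Lie algebra on generators $\sigma_3,\sigma_5,\dots$ \cite{BrMTZ}. A proof that the two coincide has recently been given in \cite{OpenAI}; see also \cite{WDD}.
\item The $g$-loop part of $\h$ is the weight zero compactly supported cohomology of the moduli space of curves $\mathcal M_g$ \cite{CGP}.
\item The dimensions of $\h$ are known up to eleven loops, and in a few degrees beyond \cite{W11}.
\end{enumerate}

\subsection{Comments and questions}
Let $\Omega_\can$ be the exterior algebra on the invariant forms $\omega^5,\omega^9,\omega^{13},\dots$. Brown conjectured that the free Lie algebra on $\Omega_\can$ embeds into $\h$ \cite[Conjecture~2.5]{Brown}. This would extend the freeness in (1) to classes of positive degree. Willwacher gave a counterexample to the strong form of this conjecture: the class of degree $7$ at ten loops, which corresponds to $\omega^9\wedge\omega^{17}$, commutes with $\sigma_3$ \cite{W11}.

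This leaves two questions.
\begin{enumerate}
\item Is this relation an accident of low loop order? In other words, does $\h$, or the part of it which comes from canonical forms, become free after a finite modification?
\item If not, where do the relations come from?
\end{enumerate}
We shall answer the first question in the negative, and derive infinitely many relations from the exterior product on $\Omega_\can$.

\section{Overview of contents}

\subsection{An abelian retract}
Our main result is the following.

\begin{thm}\label{thm:main}
The classes $y_m$ are non-zero, and they satisfy
\[
[\sigma_3,y_m]=0\quad (m\geq2),\qquad\qquad [y_m,y_n]=0\quad (m\geq2,\ n\geq3).
\]
In particular, $\sigma_3,y_3,y_4,y_5,\dots$ form a basis of an abelian Lie subalgebra $\mathfrak a\subset\h$.
\end{thm}

Since $y_n$ is odd, the case $m=n$ is not a formal consequence of antisymmetry.

\begin{cor}\label{cor:main}
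The subalgebra $\mathfrak a$ is a retract of $\h$. Consequently:
\begin{enumerate}
\item[$(i)$] The Lie algebra cohomology of $\h$ contains a polynomial ring on infinitely many generators. In particular, $\h$ has infinite cohomological dimension.
\item[$(ii)$] For every $N\geq6$, a minimal homogeneous presentation of $\h$ has at least $\lfloor N/2\rfloor-2$ relations in loop order $4N+4$.
\item[$(iii)$] No graded subalgebra of finite codimension in $\h$ is free.
\end{enumerate}
\end{cor}

\subsection{Canonical forms on trivalent graphs}
Write $\omega_k=\omega^{4k+1}$. For a non-empty finite set $S$ of positive integers, let $\omega_S$ be the product of the $\omega_k$ for $k\in S$, in increasing order. Brown's canonical integrals $G\mapsto I_G(\omega_S)$ define a cochain $I(\omega_S)\in\GC\otimes\R$. It involves several loop orders and is not closed in general. Its trivalent part, however, is always closed, and we denote its class by
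\[
\tau(\omega_S)\in\h_{\rm top}\otimes\R .
\]
When this is non-zero, it is the class of the part of $I(\omega_S)$ of lowest loop order.

\begin{thm}\label{thm:quadratic}
For every $S$ we have
\[
\sum_{S=A\sqcup B}(-1)^{|A|}\sgn(A,B)\,[\tau(\omega_A),\tau(\omega_B)]=0,
\]
where $A$, $B$ are non-empty and $\omega_A\wedge\omega_B=\sgn(A,B)\,\omega_S$.
\end{thm}

To use these relations we must know which terms are non-zero, and how they are related to each other. Put
\[
w_k=(2k+1)\binom{4k+2}{2k+1}\zeta(2k+1).
\]
For $k+l=3m$, let $c_{k,l}$ be the coefficient of $x^{2k}y^{2l}$ in
\[
\big(xy(x+y)\big)^{2m-1}(y-x)(2x+y)(x+2y).
\]

\begin{thm}\label{thm:pairs}
Let $1\leq k<l$. Then $\tau(\omega_k\wedge\omega_l)$ is non-zero if and only if $k+l=3m$ for an integer $m\leq k$. In this case
\[
\tau(\omega_k\wedge\omega_l)=\pm\frac{(2k)!\,(2l)!\,(2m)!}{4\,\big((4m+1)!\big)^2}\;c_{k,l}\,w_kw_l\;y_m .
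\]
\end{thm}

Thus $\lceil m/2\rceil$ different canonical forms give multiples of the same class $y_m$. This freedom allows us to isolate a single bracket in Theorem~\ref{thm:quadratic}, which proves Theorem~\ref{thm:main}. The forms which give $y_m$ only involve the $\omega_k$ with $k\geq m$. Discarding finitely many primitive forms therefore still leaves an infinite commuting family.

Theorem~\ref{thm:quadratic} is proved in Section~\ref{sect:stokes}. In Section~\ref{sect:hub} we restrict attention to graphs with at most one vertex which is not trivalent. On these, Stokes' formula becomes a recursion which can be solved starting from the wheel integrals. Section~\ref{sect:ribbon} constructs a weight system which shows that the solution is non-zero. The proofs are completed in Sections~\ref{sect:pairs} and~\ref{sect:commute}.

\subsection{Questions}
These results do not determine $\h$, and they give no new free subalgebra of it. Willwacher suggests in \cite{W11} that a weaker form of Brown's conjecture might survive, in which vanishing brackets are replaced by classes of higher loop order. We do not decide this. We also do not know whether $[y_2,y_2]$ vanishes.

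Theorem~\ref{thm:main} makes the triple Massey products of the $y_m$, $m\geq3$, well-defined. It would be interesting to compute them, since they are possible obstructions to the formality of $\GC$.

\subsection{Related work}
The closest result is Willwacher's \cite{W11}. It is the case $m=2$ of $[\sigma_3,y_m]=0$, and was obtained from computer calculations and the spectral sequence of \cite{KWZ}. Our proofs use neither. They rely on Brown's Stokes formula \cite{Brown}, the wheel integrals of Brown and Schnetz \cite{BS}, and \v Zivkovi\'c's homotopy for $\delta^*$ \cite{Z}. Brown, Hu and Panzer \cite{BHP} write Stokes' formula in terms of the Lie bracket in the case of the odd graph complex.

The diagrams of Section~\ref{sect:hub} are hairy graphs whose hairs have been joined at a vertex, as in \cite{Z}. Lemma~\ref{lem:merge} and the weight system of Section~\ref{sect:ribbon} adapt standard constructions for Jacobi diagrams \cite{BN} to our sign rule. The weight system is also a formal version of Barannikov's matrix model with an odd trace \cite{Bar}. For the description of two-loop diagrams by polynomials, see \cite{CCTW}.

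\section{Canonical integrals and Stokes' formula}\label{sect:stokes}

We state the results which we use from the literature, and deduce the quadratic relations.

\subsection{Reminders on canonical integrals}
Let $\Lambda_G$ be the Laplacian matrix of $G$, of size $h_G$. The form $\omega_k$ is given on $G$ by $\tr\big((\Lambda_G^{-1}d\Lambda_G)^{4k+1}\big)$. For a canonical form $\omega$ of degree $e_G-1$, the number $I_G(\omega)$ is its integral over the simplex $\sigma_G=\R_{>0}^{e_G}/\R_{>0}$. We orient the simplex by putting the radial direction first. For other values of $e_G$ we set $I_G(\omega)=0$. We need the following facts.

\begin{enumerate}
\item[(C1)] The integral $I_G(\omega_S)$ is finite. It vanishes if $G$ has a tadpole, a bridge, a vertex of degree $\leq2$, or a separating vertex \cite[Corollary~8.3]{Brown}.
\item[(C2)] The form $\omega_k$ vanishes on $G$ if $h_G\leq 2k$ \cite[Proposition~4.5]{Brown}.
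\item[(C3)] $I_G(\omega_k)=0$ unless $e_G=2h_G$ \cite[Lemma~8.4]{Brown}.
\item[(C4)] For the wheel with $2k+1$ spokes, $I_{W_{2k+1}}(\omega_k)=\pm w_k$ \cite{BS}.
\end{enumerate}
A trivalent graph with $e_G=2h_G$ has three loops. Hence (C3) and (C4) give
\begin{equation}\label{single}
\tau(\omega_1)\in\R^\times\sigma_3,\qquad\qquad \tau(\omega_k)=0\quad (k\geq2).
\end{equation}

Stokes' formula \cite[Theorem~8.5]{Brown} takes the following form on cochains.

\begin{prop}\label{prop:stokes}
With the notation of Theorem~\ref{thm:quadratic},
\begin{equation}\label{stokes}
(d^*-\delta^*)I(\omega_S)=-\frac12\sum_{S=A\sqcup B}(-1)^{|A|}\sgn(A,B)\,[I(\omega_A),I(\omega_B)] .
\end{equation}
\end{prop}

\begin{proof}
Only the signs need to be explained. The cited formula is a sum over the facets $\sigma_\gamma\times\sigma_{G/\gamma}$ of a compactification of $\sigma_G$, where $\gamma$ is a single edge or a bridgeless subgraph. On each facet the form restricts to its coproduct. Orient the graphs by $G=\gamma\wedge G/\gamma$. Moving the radial coordinate of $G/\gamma$ past $\sigma_\gamma$ shows that the facet occurs with sign $(-1)^{e_\gamma-1}$, up to an overall sign.

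The facets where $\gamma$ is an edge give $d^*I(\omega_S)$. Those where $G/\gamma$ is an edge $e$ give $-\delta^*I(\omega_S)$, because $\gamma\wedge e=(-1)^{e_\gamma}e\wedge\gamma$. A disconnected $\gamma$ has the same Laplacian as a one-vertex join of its components, so it does not contribute. By (C1), the remaining facets give
\[
\sum_{S=A\sqcup B}(-1)^{|A|}\sgn(A,B)\,I(\omega_A)*I(\omega_B).
\]
The cochain $I(\omega_A)$ has parity $|A|+1$, and $\sgn(B,A)=(-1)^{|A||B|}\sgn(A,B)$. The terms $(A,B)$ and $(B,A)$ therefore combine into a bracket.
\end{proof}

\subsection{The quadratic relations}
The operator $\delta^*$ is called $\nabla$ in \cite{KWZ}. The next statement is due to \v Zivkovi\'c \cite{Z}, who showed that deleting a vertex gives a null-homotopy for it. See also \cite[Corollary~4.4]{WTri}.

\begin{lem}\label{lem:nabla}
If $a\in\GC$ satisfies $d^*a=0$, then $\delta^*a$ is $d^*$-exact.
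\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Let $I_s(\omega)$ be the component of $I(\omega)$ of defect $s$. Brackets have defect $\geq3$, and the image of $\delta^*$ has defect $\geq2$. The component of \eqref{stokes} of defect zero therefore reads $d^*I_1(\omega_S)=0$. Its component of defect three is
\[
d^*I_4(\omega_S)-\delta^*I_1(\omega_S)=-\frac12\sum_{S=A\sqcup B}(-1)^{|A|}\sgn(A,B)\,[I_0(\omega_A),I_0(\omega_B)].
\]
The left-hand side is exact by Lemma~\ref{lem:nabla}.
\end{proof}

\section{Graphs with a hub}\label{sect:hub}

We define two maps from the graph complex to a space of diagrams, and compute their effect on each term of Stokes' formula.

\subsection{Diagrams}

\begin{defn}
A \emph{diagram} is an oriented graph with a distinguished vertex, the \emph{hub}, such that all other vertices are trivalent. It need not be connected, and tadpoles are allowed except at the hub. The edges at the hub are called \emph{legs}.

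Let $\B$ be the span of isomorphism classes of diagrams, with the usual rule for orientations, modulo the following \emph{IHX relations}. If $H$ is like a diagram except for one four-valent vertex other than the hub, then the three splittings $n\wedge H$ of that vertex sum to zero. Here and below, $n$ denotes the new edge.
\end{defn}

The space $\B$ is graded by the number $L$ of legs and by the \emph{excess}
\[
E=\#\{\text{vertices other than the hub}\}-L .
\]
A diagram has $2L+3E/2$ edges. It is zero if two legs end at the same vertex, so $E\geq0$ on $\B$. We also write $E$ for the operator which multiplies a diagram by its excess.

For two legs $e,f$ of a diagram $D$, let $D_{e,f}$ be obtained by moving them from the hub to a new vertex, and joining this vertex to the hub by an edge $n$. It is oriented by $n\wedge D$.

\begin{lem}\label{lem:merge}
For every diagram $D$, we have $\sum_{\{e,f\}}D_{e,f}=0$ in $\B$.
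\end{lem}

\begin{proof}
Fix a leg $e$, and let $u_0$ be its other endpoint. Let $\eta$ be a half-edge of an edge $f\neq e$. Subdivide $f$ and move the hub end of $e$ to the new vertex. Call $n$ the piece of $f$ which contains $\eta$, keep the name $f$ for the other piece, and orient the result $D_\eta$ by $n\wedge D$.

The two halves of $f$ give diagrams which differ by exchanging $n$ and $f$. Hence $\sum_\eta D_\eta=0$. Now group the terms according to the vertex $u$ of $\eta$. If $u$ is neither the hub nor $u_0$, the three terms form an IHX relation. If $u=u_0$, then $n$ and $e$ form a double edge. The terms at the hub remain, so $\sum_{f\neq e}D_{e,f}=0$. Now sum over $e$.
\end{proof}

We need two operations on $\B$. If $D$ has at least five legs, let $TD$ be the sum over all ways of moving three legs from the hub to a new trivalent vertex. The set of edges and its ordering are unchanged. If $D$ has fewer legs, put $TD=0$. The operator $T$ lowers $L$ by $3$ and raises $E$ by $4$.

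For diagrams $D$ and $D'$, let $D\circ D'$ be the following sum over legs $e$ of $D$ and $f$ of $D'$. Delete $e$, move the hub end of $f$ to the vertex where $e$ ended, and identify the two hubs. The orientation is $(D\backslash e)\wedge D'$, where $D=e\wedge D\backslash e$. If both diagrams have an even number of edges, then
\begin{equation}\label{antisym}
D'\circ D=-D\circ D' .
\end{equation}
Indeed, corresponding terms differ by reversing the three odd factors in $(D\backslash e)\wedge f\wedge(D'\backslash f)$.

\subsection{Two maps to diagrams}
Define linear maps $\lambda,\Phi\colon\GC\to\B$ by
\[
\lambda(G)=\sum_v\,(G,v),\qquad\qquad \Phi(G)=\sum_v\ \sum_{e\text{ at }v}\,(G\backslash e,v),
\]
where $v$ is the hub, $G=e\wedge G\backslash e$, and only those terms are kept which are diagrams. In a term of $\Phi(G)$, the other endpoint $w$ of $e$ is four-valent in $G$, and all vertices except $v$ and $w$ are trivalent. The formulae respect isomorphisms and orientations. They may therefore be applied to graphs with double edges, on which they give zero.

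\begin{prop}\label{prop:hub}
The following identities hold:
\begin{enumerate}
\item[$(i)$] $\lambda\, d^*=0$,
\item[$(ii)$] $\Phi\, d^*=T\lambda$,
\item[$(iii)$] $\Phi\,\delta^*=E\lambda$,
\item[$(iv)$] $\Phi[a,b]=2\,\lambda(a)\circ\lambda(b)$ for $a$, $b$ of even degree.
\end{enumerate}
\end{prop}

\begin{proof}
$(i)$ The terms of $\lambda(d^*G)$ whose hub is not an endpoint of $n$ form IHX relations. In the remaining terms, two legs have been split off the hub of a diagram $(G,v)$ with $\deg v\geq4$. They cancel by Lemma~\ref{lem:merge}.

$(ii)$ Consider first the terms of $\Phi(d^*G)$ in which the deleted edge is $n$. Three half-edges have been split off a vertex $v$, at least two remain at $v$, and all other vertices of $G$ are trivalent. These terms add up to $T\lambda(G)$.

Now fix an edge $e$ of $G$ to be deleted, with endpoints $v$ and $w$, the hub being at the end $v$. We sum over all splittings which give a diagram. Each is oriented by $-n\wedge(G\backslash e)$, and there are three cases.
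\begin{itemize}
\item A vertex other than $v,w$ is split. It is four-valent, and we obtain an IHX relation.
\item The vertex $w$ is split. It is four-valent in $G\backslash e$, and $e$ may end at either of the two new vertices. We obtain twice an IHX relation.
\item The vertex $v$ is split. Then $(G\backslash e,v)$ is a diagram with at least three legs, and any two of them may be split off. The sum vanishes by Lemma~\ref{lem:merge}.
\end{itemize}

$(iii)$ Both endpoints of the added edge $n$ have degree $\geq4$. In a term of $\Phi(\delta^*G)$ they must therefore be $v$ and $w$, and $(G,v)$ is a diagram. If the deleted edge is $n$, we obtain $(G,v)$ once for each vertex $w\neq v$. Otherwise the deleted edge is a leg parallel to $n$, and we obtain $-(G,v)$ once for each leg.

$(iv)$ Insert a graph $A$ into a vertex $u$ of a graph $B$. The terms in which all half-edges at $u$ go to a single vertex of $A$ are one-vertex joins, and they cancel in $[A,B]$. In any other term, at least two vertices of $A$ receive a half-edge, and so have degree $\geq4$. For the term to contribute to $\Phi$, these must be exactly $v$ and $w$. Then $w$ is trivalent in $A$ and receives exactly one half-edge, the deleted edge belongs to $A$, and both $(A,v)$ and $(B,u)$ are diagrams. These contributions add up to $\lambda(A)\circ\lambda(B)$. We conclude by \eqref{antisym}.
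\end{proof}

\section{A weight system from ribbon graphs}\label{sect:ribbon}

We now map diagrams to polynomials in such a way that $T$ becomes a differential operator with constant coefficients.

\subsection{Diagrams as polynomials}
Let $\B^c$ be the direct summand of $\B$ spanned by diagrams of positive excess which are connected after removing the hub. Take such a diagram with no double edge at the hub. Deleting the hub and the legs, and smoothing two-valent vertices, leaves a connected trivalent graph $\Gamma$ with $E$ vertices. We call it the \emph{core}. It may have tadpoles and double edges.

For a directed edge $e$ of $\Gamma$, let $X_e$ be the operation of attaching a leg $f$ to $e$. In the orientation, $e$ is replaced by
\begin{equation}\label{insert}
e'\wedge f\wedge e'',
\end{equation}
where $e'$ and $e''$ are the first and second pieces of $e$. These operations commute, and reversing the direction of $e$ changes the sign of $X_e$. Thus $\B^c$ is spanned by pairs $(\Gamma,P)$, where $P$ is a polynomial in the $X_e$.

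An IHX relation is trivial if $H$ has a double edge. In any other IHX relation, the four-valent vertex carries one leg or none. This gives two kinds of relations:
\begin{enumerate}
\item[(R1)] At each vertex of $\Gamma$, the three outgoing variables $X_e$ sum to zero.
\item[(R2)] The IHX relation holds at each edge of $\Gamma$ which has distinct endpoints and carries no legs.
\end{enumerate}

\subsection{Definition of the weight system}
A \emph{ribbon structure} on $\Gamma$ is a cyclic order of the half-edges at each vertex. It determines a surface of some genus $g$ with $r$ faces. We use the classical cell decomposition of moduli space \cite[Section~2]{K}: metric ribbon graphs with vertices of degree $\geq3$ and $r$ numbered faces form the orbifold $\mathcal M_{g,r}\times\R_{>0}^r$, and its top cells correspond to trivalent graphs. This orbifold is connected and oriented, and a permutation of the faces multiplies the orientation by its sign.

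For an oriented trivalent ribbon graph with numbered faces, let $\varepsilon=\pm1$ compare the orientation of its cell, given by the order of the edges, with that of the orbifold. It has the following properties.
\begin{enumerate}
\item[(O1)] Renumbering the faces multiplies $\varepsilon$ by the sign of the permutation.
\item[(O2)] If a ribbon graph $H$ is trivalent except for one four-valent vertex, then its two ribbon splittings $n\wedge H$ have opposite signs $\varepsilon$. We call the passage from one to the other a \emph{flip}.
\item[(O3)] Any two trivalent ribbon graphs of type $(g,r)$ with numbered faces are related by flips.
\end{enumerate}
Let $\Alt$ be the projector of $\Q[z_1,\dots,z_r]$ onto antisymmetric polynomials. Define
\[
W_{g,r}(\Gamma,P)=\sum_\rho\varepsilon(\Gamma,\rho)\,\Alt P\big(X_e=z_{\mathrm{left}(e)}-z_{\mathrm{right}(e)}\big),
\]
where $\rho$ runs over ribbon structures of type $(g,r)$, and $\mathrm{left}(e)$, $\mathrm{right}(e)$ are the faces on the two sides of $e$. By (O1), the numbering of the faces does not matter.

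The substitution satisfies (R1). In (R2), each of the three graphs has four choices of cyclic orders at the two ends of $n$. These twelve terms are the two ribbon splittings of each of the six cyclic orders at the four-valent vertex, and they cancel in pairs by (O2). Hence $W_{g,r}$ is well-defined on $\B^c$.

\subsection{The action of $T$}
Write $\partial_i=\partial/\partial z_i$.

\begin{prop}\label{prop:T}
For every $D\in\B^c$ with at least five legs,
\[
W_{g+1,r}(TD)=\pm\frac16\sum_{i=1}^r\partial_i^3\,W_{g,r}(D),
\]
where the sign only depends on $g$ and $r$.
\end{prop}

\begin{proof}
Expanding the substitution for $X_e$ amounts to placing each leg on one side of its edge. The minus sign for the right side is absorbed by reversing the direction of the edge. Each leg is then inserted by the rule \eqref{insert}, in the direction which has its face on the left. The exponent of $z_i$ counts the legs in face $i$.

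To compute the weight of $TD$, we choose in addition three legs and a cyclic order at the new vertex. The new core $\Gamma'$ is obtained from $\Gamma$ by attaching a tripod along three feet. By the \emph{type} of the attachment we mean the list of faces containing the feet, the cyclic order of the feet in each face and at the new vertex, and a numbering of the resulting faces.

We claim that $\varepsilon(\Gamma')/\varepsilon(\Gamma)$ only depends on the type and on the genus and number of faces of $\Gamma$. Slide a foot $f$ along the boundary of its face, past a vertex, from an edge $e_1$ to the next edge $e_2$. This is a flip of $\Gamma'$. Before it, the orientation contains $e_1\wedge f\wedge n$, and afterwards it contains $n\wedge f\wedge e_2$. The exchange of $n$ and $f$ cancels the sign in (O2), so $\varepsilon(\Gamma')$ is unchanged. Next, to flip an edge of $\Gamma$, first slide the feet off that edge. The flip then changes both $\varepsilon(\Gamma)$ and $\varepsilon(\Gamma')$ by $-1$. The claim follows from (O3).

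Now average over the numberings of the faces of $\Gamma$. By the claim, each type contributes a fixed operator, applied to a component $F$ of the weight of $D$ and followed by $\Alt$. The polynomial $F$ is antisymmetric. Up to renumbering there are four cases; we suppress the variables of the unaffected faces.
\begin{enumerate}
\item The feet lie in faces $1$, $2$ and $3$. These faces merge, and the operator gives $(\partial_1\partial_2\partial_3F)(z,z,z)$. This is zero by antisymmetry.

\item Two feet lie in face $1$ and one in face $2$. Face $1$ is cut into two arcs. One of them merges with face $2$ into a face with variable $z'$, and the other bounds a face with variable $z''$. Put $K=\partial_1\partial_2F$, which is antisymmetric. Counting the choices of legs gives
\[
\frac{K(z',z')-K(z'',z')}{z'-z''}=\frac{K(z',z'')}{z'-z''}.
\]
This is symmetric in $z',z''$, and is killed by $\Alt$.

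\item All feet lie in face $1$, and the cyclic order is such that this face is cut into three faces. The operator sends $z_1^p$ to $p/3$ times the complete symmetric polynomial of degree $p-3$ in the three new variables. It is killed by $\Alt$.

\item All feet lie in face $i$, with the other cyclic order. The face remains a single face and the genus increases by one. The operator sends $z_i^p$ to $\binom p3z_i^{p-3}$, so it is $\frac16\partial_i^3$.
\end{enumerate}
In the last case we keep the numbering of the faces. The sign is then independent of $i$, by (O1) applied to both $\Gamma$ and $\Gamma'$.
\end{proof}

\section{Products of two primitive forms}\label{sect:pairs}

In this section we prove Theorem~\ref{thm:pairs}. The form $\omega_k\wedge\omega_l$ pairs with graphs which have $4(k+l)+3$ edges. Such a graph can only be trivalent if $3$ divides $k+l$. We therefore fix $m\geq1$, and assume throughout that $k+l=3m$ and $1\leq k<l$.

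\subsection{Diagrams of excess two}
Let $V\subset\B^c$ be the subspace of excess $2$ with $6m$ legs. The possible cores are the theta graph and the dumbbell, which consists of two tadpoles joined by a bridge. Let $X_1$, $X_2$ be the variables of the two tadpoles, and put
\[
\theta_{k,l}=\big(\text{dumbbell},\,X_1^{2k}X_2^{2l}\big)\in V .
\]
The dumbbell has four ribbon structures, all of type $(0,3)$. They are permuted transitively by reversing the tadpoles, which preserves both the orientation and the polynomial. Hence
\begin{equation}\label{Wtheta}
W_{0,3}(\theta_{k,l})=\pm4\Alt\big((z_1-z_3)^{2k}(z_2-z_3)^{2l}\big).
\end{equation}
Let $\Delta=(\partial_1-\partial_2)(\partial_1-\partial_3)(\partial_2-\partial_3)$. For $1\leq j\leq m$, define a linear form on $V$ by
\[
\ell_j(\theta)=\Delta\,(\partial_1\partial_2\partial_3)^{2j-1}(\partial_1^2+\partial_2^2+\partial_3^2)^{3(m-j)}\,W_{0,3}(\theta).
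\]
This differential operator is antisymmetric of order $6m$, so we may omit $\Alt$ when applying it to \eqref{Wtheta}. Moreover $\partial_3$ acts there as $-\partial_1-\partial_2$. Up to sign and a non-zero factor independent of $k$, the number $\ell_j(\theta_{k,l})$ is therefore $(2k)!\,(2l)!$ times the coefficient of $x^{2k}y^{2l}$ in
\begin{equation}\label{Bj}
\big(xy(x+y)\big)^{2j-1}(x^2+xy+y^2)^{3(m-j)}(2y^3+3xy^2-3x^2y-2x^3).
\end{equation}
For $j=m$, this coefficient is $c_{k,l}$.

\begin{lem}\label{lem:basis}
The elements $\theta_{k,3m-k}$ with $1\leq k\leq m$ form a basis of $V$. Furthermore, $c_{k,l}=0$ for $k<m$, and $c_{k,l}>0$ for $m\leq k<l$, with $c_{m,2m}=4m+1$.
\end{lem}

\begin{proof}
By (R1), the variable of the bridge of a dumbbell is zero. Applying (R2) to the bridge shows that $V$ is spanned by diagrams whose core is the theta graph. Permuting its three edges multiplies the orientation by the sign of the permutation. So $V$ is a quotient of the antisymmetric part of $\Q[X_1,X_2,X_3]/(X_1+X_2+X_3)$ in degree $6m$. The antisymmetric part is free over the ring of invariants, which has generators of degrees $2$ and $3$, on one element of degree $3$. The equation $2p+3q=6m-3$ has $m$ solutions in non-negative integers. Hence $\dim V\leq m$.

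The coefficient of $x^{2k}y^{2l}$ in \eqref{Bj} is zero for $k<j$. For $k=j$ it is
\[
2(2j-1)+6(m-j)+3=6m-2j+1\neq0 .
\]
The matrix $\big(\ell_j(\theta_{k,3m-k})\big)_{1\leq j,k\leq m}$ is therefore triangular and invertible. This proves the first statement and gives the values of $c_{k,l}$ for $k\leq m$.

Finally let $m\leq k<l$, and put $N=2m-1$ and $i=2k-N$. Then $1\leq i\leq m$, and
\[
c_{k,l}=2\left(\binom Ni-\binom N{i-3}\right)+3\left(\binom N{i-1}-\binom N{i-2}\right).
\]
Since $2i-3<N$, both differences are positive.
\end{proof}

\subsection{Solving Stokes' formula}
Let $a=I(\omega_k\wedge\omega_l)$, and let $a_0$ be its trivalent part.

\begin{prop}\label{prop:solve}
In $\B\otimes\R$ we have
\[
\lambda(a_0)=\pm\frac{(2m)!}{2\,(4m)!}\,w_kw_l\;T^{2m-1}\theta_{k,l}.
\]
\end{prop}

\begin{proof}
By (C1) and (C3), a diagram which occurs in $\lambda(I(\omega_k))$ has excess zero and remains connected without its hub. Every other vertex then carries exactly one leg, so the diagram is a wheel with the hub at its centre. This diagram has $2(2k+1)$ automorphisms. By (C4),
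\[
\lambda(I(\omega_k))=\pm\frac{w_k}{2(2k+1)}\,W_{2k+1}.
\]
The rotations of an odd wheel preserve its orientation and permute its legs transitively. Hence $W_{2k+1}\circ W_{2l+1}=\pm(2k+1)(2l+1)\,\theta_{k,l}$.

Formula \eqref{stokes} reads $(d^*-\delta^*)a=[I(\omega_k),I(\omega_l)]$. Applying $\Phi$ and using Proposition~\ref{prop:hub}, we obtain
\begin{equation}\label{recursion}
(T-E)\,\lambda(a)=\pm\tfrac12\,w_kw_l\,\theta_{k,l}.
\end{equation}
The diagrams in $\lambda(a)$ have $2L+3E/2=12m+3$ edges. We can thus write $\lambda(a)=\sum_{j=0}^{2m-1}\lambda_j$, where $\lambda_j$ has excess $4j+2$ and $6m-3j$ legs. Equation \eqref{recursion} becomes
\[
2\lambda_0=\pm\tfrac12\,w_kw_l\,\theta_{k,l},\qquad\qquad (4j+2)\lambda_j=T\lambda_{j-1}\quad(1\leq j\leq 2m-1).
\]
The component with three legs is $\lambda_{2m-1}=\lambda(a_0)$, and $\prod_{j=0}^{2m-1}(4j+2)=(4m)!/(2m)!$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pairs}}
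For a diagram with three legs, let $\pi$ denote the class in $\h_{\rm top}$ of the underlying trivalent graph, or zero if that graph is disconnected or has a tadpole. The map $\pi$ respects the IHX relation attached to a graph $H$. Indeed, if $H$ is connected and has no tadpole, the relation maps to the class of $d^*H$. Otherwise each of its terms is disconnected, or has a tadpole or a double edge.

The graphs in $a_0$ have $8m+2$ vertices, so $\pi\lambda(a_0)=(8m+2)\,\tau(\omega_k\wedge\omega_l)$. By the definition of $Y_{k,l}$, we also have $\pi T^{2m-1}\theta_{k,l}=\pm(2m)!\,[Y_{k,l}]$. Proposition~\ref{prop:solve} now gives
\begin{equation}\label{tauY}
\tau(\omega_k\wedge\omega_l)=\pm\frac{\big((2m)!\big)^2}{4\,(4m+1)!}\,w_kw_l\,[Y_{k,l}].
\end{equation}

Suppose that $k<m$. The graphs in $a_0$ have $4m+2\leq2l$ loops, so $a_0=0$ by (C2). By \eqref{tauY}, the linear map $\pi T^{2m-1}\colon V\to\h_{\rm top}$ kills $\theta_{k,l}$. By Lemma~\ref{lem:basis}, these $m-1$ elements span the kernel of $\ell_m$. Hence $\pi T^{2m-1}$ factors through $\ell_m$, and for all $k$ we find that
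\begin{equation}\label{Yy}
[Y_{k,l}]=\pm\frac{\ell_m(\theta_{k,l})}{\ell_m(\theta_{m,2m})}\,y_m=\pm\frac{(2k)!\,(2l)!\,c_{k,l}}{(2m)!\,(4m+1)!}\;y_m .
\end{equation}
Together with \eqref{tauY}, this is the stated formula.

Since $c_{k,l}>0$ for $k\geq m$, it only remains to show that $y_m\neq0$. Take $(k,l)=(m,2m)$. On translation-invariant polynomials in three variables, $\frac16\sum_i\partial_i^3=\frac12\partial_1\partial_2\partial_3$. By Proposition~\ref{prop:T},
\[
\Delta\,W_{2m-1,3}\big(T^{2m-1}\theta_{m,2m}\big)=\pm2^{1-2m}\,\ell_m(\theta_{m,2m})\neq0 .
\]
Hence $\lambda(a_0)\neq0$ by Proposition~\ref{prop:solve}, and $a_0$ is not exact by Proposition~\ref{prop:hub}$(i)$. Its class is a multiple of $y_m$ by \eqref{tauY}, so $y_m\neq0$. \qed

\section{Commuting classes}\label{sect:commute}

We now combine the quadratic relations with the evaluation of $\tau$. Call $\{k,l\}$ a \emph{pair of level $m$} if $k+l=3m$ and $m\leq k<l$. By Theorem~\ref{thm:pairs}, $\tau(\omega_k\wedge\omega_l)$ is a non-zero multiple of $y_m$ for such a pair. It is zero if $\{k,l\}$ is not a pair of any level.

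\subsection{Proof of Theorem~\ref{thm:main}}
We have already shown that $y_m\neq0$. Let $m\geq2$, and apply Theorem~\ref{thm:quadratic} to $S=\{1,m,2m\}$. Every decomposition of $S$ involves a singleton, and by \eqref{single} only the singleton $\{1\}$ contributes. Hence $[\sigma_3,y_m]=0$.

Now let $S$ consist of four integers $\geq2$. Singletons do not contribute, so the relation has one term for each of the three ways of dividing $S$ into two halves:
\begin{equation}\label{three}
\sum_{\{A,B\}}\pm[\tau(\omega_A),\tau(\omega_B)]=0 .
\end{equation}

In a pair of any level, either both members are divisible by $3$ or neither is. Call the pair \emph{divisible} in the first case. There is a non-divisible pair of every level $m\geq2$: take $k=m$ if $3\nmid m$, and $k=m+1$ otherwise. There is a divisible pair of level $3$, namely $\{3,6\}$. There is also one of every level $n\geq5$, since $k$ may then be any of $n$, $n+1$, $n+2$.

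Let $S$ be the union of a non-divisible pair of level $m\geq2$ and a divisible pair of level $n$. A member of the first plus a member of the second is never divisible by $3$. Only one term of \eqref{three} therefore survives, and
\begin{equation}\label{most}
[y_m,y_n]=0\qquad\text{for }m\geq2\text{ and }n\in\{3,5,6,7,\dots\}.
\end{equation}
By symmetry, this leaves only $[y_2,y_4]$ and $[y_4,y_4]$.

For $S=\{2,4,5,7\}$, neither $\{2,5\}$ nor $\{2,7\}$ is a pair of any level. The remaining division, into $\{2,4\}$ and $\{5,7\}$, gives $[y_2,y_4]=0$.

For $S=\{4,5,7,8\}$, the set $\{4,7\}$ is not a pair of any level. The division into $\{4,5\}$ and $\{7,8\}$ gives a multiple of $[y_3,y_5]$, which vanishes by \eqref{most}. The remaining division, into $\{4,8\}$ and $\{5,7\}$, gives $[y_4,y_4]=0$.

All these brackets are rational classes, so their vanishing over $\R$ implies their vanishing over $\Q$. \qed

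\subsection{Proof of Corollary~\ref{cor:main}}
Choose a linear projection $\h\to\mathfrak a$ which preserves the degree and the loop order. It kills all classes of positive defect, and hence all brackets. Since $\mathfrak a$ is abelian, it is a morphism of Lie algebras. Thus $\mathfrak a$ is a retract of $\h$, and its Lie algebra homology and cohomology are retracts of those of $\h$.

The cohomology of $\mathfrak a$ is the tensor product of an exterior algebra on the dual of $\sigma_3$ with a polynomial ring on the duals of the odd elements $y_3,y_4,\dots$. This proves $(i)$.

The relations in a minimal presentation are counted by the second Lie algebra homology of $\h$. In loop order $4N+4$, it contains the independent classes $y_m\cdot y_n$ with $3\leq m\leq n$ and $m+n=N$. There are $\lfloor N/2\rfloor-2$ of them, which proves $(ii)$.

A graded subalgebra of finite codimension contains some $y_n$ with $n\geq3$, since these classes have distinct degrees. It therefore contains a non-zero odd element $y$ with $[y,y]=0$. This is impossible in a free graded Lie algebra: its enveloping algebra is a tensor algebra, which has no zero divisors, and $[y,y]=2y^2$ there. \qed

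\section{Examples}

\subsection{Low loop orders}
The following table lists the products of two primitive forms which give a non-zero multiple of $y_m$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|l}
\text{Class}&\text{Loops}&\text{Degree}&\text{Canonical forms}\\ \hline
y_1&6&3&\omega^5\wedge\omega^9\\
y_2&10&7&\omega^9\wedge\omega^{17}\\
y_3&14&11&\omega^{13}\wedge\omega^{25},\quad \omega^{17}\wedge\omega^{21}\\
y_4&18&15&\omega^{17}\wedge\omega^{33},\quad \omega^{21}\wedge\omega^{29}\\
y_5&22&19&\omega^{21}\wedge\omega^{41},\quad \omega^{25}\wedge\omega^{37},\quad \omega^{29}\wedge\omega^{33}
\end{array}
\]
The first two rows agree with the positions proposed in \cite[Table~2]{Brown}. For instance, Theorem~\ref{thm:pairs} gives $\tau(\omega^5\wedge\omega^9)=\pm630\,\zeta(3)\zeta(5)\,y_1$.

\subsection{The form $\omega^5\wedge\omega^9\wedge\omega^{17}$}
In Brown's conjecture this form is a free generator. In Theorem~\ref{thm:quadratic} it indexes a relation, namely Willwacher's relation $[\sigma_3,y_2]=0$ at thirteen loops.

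\subsection{The form $\omega^{13}\wedge\omega^{17}\wedge\omega^{21}\wedge\omega^{25}$}
Here $c_{4,5}=33$, and \eqref{Yy} gives $13\,[Y_{4,5}]=\pm14\,y_3$. The form is thus a product of two forms which both give the class $y_3$. The corresponding relation is $[y_3,y_3]=0$, at twenty-eight loops.

The integers $13$ and $14$ also occur in the relation of Ihara and Takao attached to the cusp form of weight $20$ (see \cite{Schneps}), which holds modulo terms of higher depth:
\[
3[\sigma_3,\sigma_{17}]-10[\sigma_5,\sigma_{15}]+14[\sigma_7,\sigma_{13}]-13[\sigma_9,\sigma_{11}]\equiv0 .
\]
Its four terms correspond to $\theta_{1,8}$, $\theta_{2,7}$, $\theta_{3,6}$ and $\theta_{4,5}$, of which the first two are killed by $\pi T^5$. This comparison was not used above, and serves as a check on \eqref{Yy}.

\begin{thebibliography}{99}

\bibitem{BN} D.~Bar-Natan, On the Vassiliev knot invariants, \emph{Topology} \textbf{34} (1995), 423--472.

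\bibitem{Bar} S.~Barannikov, Noncommutative Batalin--Vilkovisky geometry and matrix integrals, \emph{C.~R. Math. Acad. Sci. Paris} \textbf{348} (2010), 359--362.

\bibitem{BrMTZ} F.~Brown, Mixed Tate motives over $\mathbb Z$, \emph{Ann. of Math.} \textbf{175} (2012), 949--976.

\bibitem{Brown} F.~Brown, Invariant differential forms on complexes of graphs and Feynman integrals, \emph{SIGMA} \textbf{17} (2021), 103, arXiv:2101.04419.

\bibitem{BHP} F.~Brown, S.~Hu, E.~Panzer, Unstable cohomology of $\mathrm{GL}_{2n}(\mathbb Z)$ and the odd commutative graph complex, arXiv:2406.12734.

\bibitem{BS} F.~Brown, O.~Schnetz, The wheel classes in the locally finite homology of $\mathrm{GL}_n(\mathbb Z)$, canonical integrals and zeta values, arXiv:2402.06757.

\bibitem{CGP} M.~Chan, S.~Galatius, S.~Payne, Tropical curves, graph complexes, and top weight cohomology of $\mathcal M_g$, \emph{J. Amer. Math. Soc.} \textbf{34} (2021), 565--594.

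\bibitem{CCTW} J.~Conant, J.~Costello, V.~Turchin, P.~Weed, Two-loop part of the rational homotopy of spaces of long embeddings, \emph{J. Knot Theory Ramifications} \textbf{23} (2014).

\bibitem{KWZ} A.~Khoroshkin, T.~Willwacher, M.~\v Zivkovi\'c, Differentials on graph complexes, \emph{Adv. Math.} \textbf{307} (2017), 1184--1214.

\bibitem{K} M.~Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function, \emph{Comm. Math. Phys.} \textbf{147} (1992), 1--23.

\bibitem{OpenAI} OpenAI, The Deligne--Drinfeld conjecture, preprint, 2026, github.com/openai/math.

\bibitem{Schneps} L.~Schneps, On the Poisson bracket on the free Lie algebra in two generators, \emph{J. Lie Theory} \textbf{16} (2006), 19--37.

\bibitem{WGRT} T.~Willwacher, M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra, \emph{Invent. Math.} \textbf{200} (2015), 671--760.

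\bibitem{WTri} T.~Willwacher, The triconnected Kontsevich graph complex, preprint, 2025.

\bibitem{W11} T.~Willwacher, The 11-loop graph cohomology, arXiv:2508.13724.

\bibitem{WDD} T.~Willwacher, The Deligne--Drinfeld conjecture after OpenAI, arXiv:2610.15592.

\bibitem{Z} M.~\v Zivkovi\'c, Differentials on graph complexes III: hairy graphs and deleting a vertex, \emph{Lett. Math. Phys.} \textbf{109} (2019), 975--1054, arXiv:1602.08316.

\end{thebibliography}

\end{document}
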